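\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\CC{{\mathbb C}}
\def\RR{{\mathbb R}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\NN{{\mathbb N}}
\def\PP{{\mathbb P}}
\def\TT{{\mathbb T}}
\def\Gm{{\mathbb G}_m}
\def\cK{{\mathcal K}}
\def\cN{{\mathcal N}}
\def\cH{{\mathcal H}}
\def\pp{{\mathfrak p}}
\newcommand{\eps}{\epsilon}
\newcommand{\BOX}{\rule{2mm}{2mm}}
\newcommand{\pf}{\noindent{\bf Proof:} }
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\rad}{rad}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{theorem}[lemma]{THEOREM}
\newtheorem{prop}[lemma]{PROPOSITION}
\newtheorem{cor}[lemma]{COROLLARY}
\newtheorem{defn}[lemma]{DEFINITION}
\newtheorem{rem}[lemma]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{Rational points of the circle and uniform $L^p$ bounds
for toral eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}
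\maketitle

\section{Introduction}

The $L^p$ norms of the eigenfunctions of the Laplacian measure how
strongly the geometry of a compact manifold allows waves to
concentrate. On the round sphere these norms can grow like a power of
the eigenvalue, at the largest rate permitted by the estimates of Sogge
\cite{So}. A flat torus of dimension two is expected to lie at the
other extreme, and the reason is arithmetic: the frequencies of an
eigenfunction are lattice points on one circle, and such points should
satisfy very few additive relations.\\

For relations with four terms this is elementary, since a nonzero
vector is a sum of two points of a given circle centered at the origin
in at most one way. In this manner Cooke \cite{Co} and Zygmund
\cite{Zy} bounded the $L^4$ norm by the $L^2$ norm, independently of
the eigenvalue. The statement that the same is true for every finite
$p$ is the two dimensional case of the problem posed by Bourgain in
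\cite{Bo}, and is commonly known as Bourgain's conjecture. The divisor
bound gives it with a loss of $\lambda^\eps$ in the eigenvalue
$\lambda$, and a loss of this kind is also present in the decoupling
method of Bourgain and Demeter \cite{BD}. Bombieri and Bourgain
\cite{BB} studied relations with six terms, which also occur in the
work of Krishnapur, Kurlberg and Wigman \cite{KKW} on nodal lines. They
showed that a circle with $N$ lattice points carries $O(N^{7/2})$ such
relations, against the expected $O(N^3)$, and obtained sharper results
for most radii.\\

Our main theorem settles the conjecture. All norms on the torus are
taken with respect to its Haar probability measure.

\begin{theorem}\label{main}
Let $\TT$ be a flat torus of dimension two and $2\le p<\infty$. Then
there is a constant $C=C(\TT,p)$ such that every eigenfunction $f$ of
the Laplacian of $\TT$ satisfies
$$\|f\|_{L^p}\le C\,\|f\|_{L^2}.$$
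\end{theorem}

The proof has one deep input. This is Vojta's inequality with truncated
counting function, conjectured in \cite{Vo} and proved in the recent
preprint \cite{OAI} of OpenAI. We state the case we need as
Theorem~\ref{vojta} and use it without reexamining its proof. A reader
who does not wish to rely on that preprint should read all our results
as consequences of Vojta's conjecture.\\

Any finite set of rational points of the unit circle becomes a set of
lattice points on a circle once denominators are cleared. So the
problem really concerns arbitrary finite sets of rational points, and
we treat it in this form. Let $K\subset\CC$ be an imaginary quadratic
field and
$$G=\{\ z\in K\ :\ |z|=1\ \}.$$
By a {\bf relation} of length $l$ we mean a tuple
$z=(z_1,\dots,z_l)\in G^l$ with $z_1+\dots+z_l=0$ in which no nonempty
proper subsum vanishes. We denote the set of these by $\cN_l$. The
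relations of length two are the pairs $(z,-z)$. All longer ones are
rarer by a power, in the following sense (see Section~6 for the proof).

\begin{theorem}\label{count}
For each $l\ge3$ there are $\eta>0$ and $C$, depending only on $K$ and
$l$, such that for all finite subsets $A_1,\dots,A_l$ of $G$,
$$|\cN_l\cap(A_1\times\dots\times A_l)|\le
C\,\big(|A_1|\cdots|A_l|\big)^{\frac12-\eta}.$$
\end{theorem}

The gain in the exponent is what removes every loss from
Theorem~\ref{main}. It also determines the distribution of the values
of an eigenfunction whose Fourier coefficients are all small. No
eigenvalue has to be excluded and no randomness is assumed.

\begin{cor}\label{gauss}
Let $f_1,f_2,\dots$ be real eigenfunctions on $\TT$ with
$\|f_j\|_{L^2}=1$, and suppose that the largest absolute value of a
Fourier coefficient of $f_j$ tends to zero. Then $f_j$ converges in
distribution, and with all its moments, to a standard Gaussian
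variable.
\end{cor}

The ingredients of the proof are as follows. The general bounds for
linear equations in multiplicative groups, such as that of Evertse,
Schlickewei and Schmidt \cite{ESS}, depend on the rank, and $G$ has
infinite rank. In their place we show, in Sections~2 and~3, that $k$
generic points of a subvariety of an algebraic torus with finite
stabilizer must together involve a set of primes whose weight grows
linearly with $k$. For this we apply Vojta's inequality to the
logarithmic forms on fiber powers, and show that the functions whose
heights it controls form a differential field. The use of fiber powers
to get uniformity goes back to Caporaso, Harris and Mazur \cite{CHM},
and the recovery of a subvariety from its jets is in the spirit of
Pillay and Ziegler \cite{PZ}.

In the opposite direction, the members of a relation on the circle are
forced to share their primes, because at every prime both the largest
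and the smallest valuation occur twice. Valuations were used to prove
$L^p$ inequalities by Bourgain and Chang in \cite{BC}. We confront
these two facts twice: in Section~5 to reach every exponent above
$1/2$, and in Section~6 to pass below it. As in the work of Bays and
Breuillard \cite{BaB}, ultraproducts let us speak of the Zariski
closure of a sequence of counterexamples.

\section{Heights and logarithmic tangent spaces}

The field $K$ is fixed throughout, and a prime means a nonzero prime
ideal $\pp$ of its ring of integers, with valuation $v_\pp$. We assume
the elementary theory of heights as found in \cite{BG}. We write $h$
for the absolute logarithmic Weil height on projective space, defined
with the maximum norm at every place. For a tuple $P=(P_1,\dots,P_n)$
we put $h(P)=h(1:P_1:\dots:P_n)$. The {\bf weight} of a prime and that
of a finite set $T$ of primes are
$$w(\pp)=\tfrac12\log N\pp,\qquad w(T)=\sum_{\pp\in T}w(\pp).$$
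If the entries of $P$ are nonzero, $\supp P$ denotes the set of primes
at which some entry is not a unit, and $\rad P=w(\supp P)$. For
$u\in K^*$ we have
\begin{equation}\label{radh}
\rad u\le\sum_\pp|v_\pp(u)|\,w(\pp)\le 2h(u).
\end{equation}

Let $W$ be a smooth geometrically integral projective variety over $K$
and $D$ a reduced divisor on $W$. Fix a model of $(W,D)$ outside
finitely many primes. For $P\in W(K)$ not on $D$, let $N^{(1)}(D,P)$ be
the total weight of the remaining primes modulo which $P$ lies on $D$.
The following is the case of rational points of
\cite[Conjecture~2.3]{Vo}, which is \cite[Theorem~A]{OAI}; see also the
statement given in \cite[Theorem~2.2]{EC}.

\begin{theorem}[Vojta's inequality]\label{vojta}
Suppose that $D$ has normal crossings. Let $L$ be a big line bundle on
$W$ and $\eps>0$. Then, for all $P\in W(K)$ outside a proper closed
subset of $W$,
$$h_{K_W+D}(P)\le N^{(1)}(D,P)+\eps\,h_L(P)+O(1).$$
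\end{theorem}

The height $h(U)$ of a linear subspace $U\subset K^N$ is the height of
its vector of Pl\"ucker coordinates.

\begin{lemma}\label{sub}
\begin{itemize}
\item[\rm (I)] If $U\subset K^a\oplus K^c$ and $U_0=U\cap K^c$, then
$h(U_0)\le h(U)$.
\item[\rm (II)] If $U_i\subset K^{N_i}$, then the subspace
$\bigoplus U_i$ of $\bigoplus K^{N_i}$ has height $\sum h(U_i)$.
\end{itemize}
\end{lemma}

\pf Let $\bar U$ be the image of $U$ in $K^a$ and let $p_I(\bar U)$ be
a nonzero Pl\"ucker coordinate of it. For index sets $J$ in the second
summand, $p_{I\cup J}(U)=\pm p_I(\bar U)\,p_J(U_0)$. Up to signs and a
scalar, the Pl\"ucker vector of $U_0$ is thus a part of that of $U$,
which gives (I). In (II) the nonzero Pl\"ucker coordinates are the
products of those of the $U_i$. \BOX\\

Let $V$ be a subvariety of $\Gm^N$ with coordinates $x_1,\dots,x_N$.
Using the forms $dx_i/x_i$, we regard the tangent space $T_PV$ at a
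smooth point $P\in V(K)$ as a subspace of $K^N$. Theorem~\ref{vojta}
will only be used through the next lemma.

\begin{lemma}\label{tangent}
Let $V\subset\Gm^N$ be a geometrically integral closed subvariety over
$K$ of dimension $e\ge1$, and let $\eps>0$. Then, for all $P\in V(K)$
outside a proper closed subset of $V$,
$$h(T_PV)\le\rad P+\eps\,h(P)+O(1).$$
\end{lemma}

\pf Let $W$ be a resolution of the closure of $V$ in $\PP^N$ on which
the reduced inverse image $D$ of the $N+1$ coordinate hyperplanes has
simple normal crossings. The pullback $L$ of ${\mathcal O}(1)$ is big,
and $h_L=h+O(1)$. The forms $\bigwedge_{i\in I}dx_i/x_i$ with $|I|=e$
are sections of $K_W+D$, not all zero. At a general point their values
are the Pl\"ucker coordinates of the tangent space. Hence
$h(T_PV)\le h_{K_W+D}(P)+O(1)$ outside a proper closed subset. With
finitely many exceptions independent of $P$, a prime modulo which $P$
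lies on $D$ belongs to $\supp P$. So $N^{(1)}(D,P)\le\rad P+O(1)$, and
Theorem~\ref{vojta} gives the result. \BOX\\

We now fix a nonprincipal ultrafilter on $\NN$ and let $\cK$ be the
ultrapower of $K$. A {\bf hyperfinite set} is the ultraproduct of a
sequence of finite sets. Cardinalities, heights, weights and so on are
computed term by term and take their values in the ultrapower of $\RR$.
Such a value is {\bf infinite} if it exceeds every real number. The
word {\em constant} always refers to an ordinary real number, and the
integers $k,l,n$ below are ordinary integers. We keep the notations $G$
and $\cN_l$ for the ultrapowers of these sets.

A construction on finite sets, such as choosing an element that
minimizes a function, can be carried out term by term on hyperfinite
sets. All the subsets we form are defined term by term and so are again
hyperfinite. We also recall that a decreasing sequence of nonempty
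hyperfinite sets has nonempty intersection (countable saturation).

By Northcott's theorem, an element of $\cK\smallsetminus K$ has
infinite height. The field $K$ is algebraically closed in $\cK$, so the
Zariski closure $V$ over $K$ of a point $Q\in\Gm^N(\cK)$ is
geometrically integral. Since $Q$ lies on no proper closed subset of
$V$ defined over $K$, Lemma~\ref{tangent} gives, when $\dim V\ge1$,
\begin{equation}\label{utangent}
h(T_QV)\le\rad Q+\eps\,h(Q)\qquad\mbox{for every constant }\eps>0.
\end{equation}
Here the term $O(1)$ has been absorbed because $h(Q)$ is infinite.

\section{The primes of a generic tuple of points}

Let $X\subsetneq\Gm^n$ be a geometrically integral closed subvariety
over $\cK$ of dimension $d\ge1$. Choose $\delta\ge1$ such that the
space $I$ of polynomials of degree at most $\delta$ vanishing on $X$
generates its ideal. List the monomials of degree at most $\delta$,
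those of higher degree first, and let
\begin{equation}\label{echelon}
x^\alpha+\sum_\beta b_{\alpha\beta}\,x^\beta
\end{equation}
be the basis of $I$ in reduced echelon form. We write $b$ for the tuple
of the nonzero $b_{\alpha\beta}$, and $y$ for the corresponding tuple
of monomial functions
$$y_{\alpha\beta}=b_{\alpha\beta}\,x^{\beta-\alpha}.$$
For a point $P$ of the torus, $y(P)$ is precisely the tuple of
coefficients in the reduced echelon basis attached to the translate
$P^{-1}X$.

The variety $X$ is defined over the countable field $E=K(b)$. We call
$(P_1,\dots,P_k)\in X(\cK)^k$ {\bf generic} if it lies on no proper
closed subset of $X^k$ defined over $E$. The members of a generic tuple
have infinite height. By countable saturation, a hyperfinite set which
is Zariski dense in $X$ contains generic $k$-tuples for every $k$.

The essential point in the following proposition is that $C$ does not
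depend on $k$.

\begin{prop}\label{generic}
There is a constant $C$ such that, for every $k\ge1$, every generic
tuple $(P_1,\dots,P_k)$ and every constant $\eps>0$,
$$\sum_{i=1}^k h(y(P_i))\le
C\,\big(\rad(P_1,\dots,P_k)+h(b)\big)+\eps\sum_{i=1}^k h(P_i).$$
\end{prop}

\pf Let $F=E(X)$. For a generic tuple and $u\in F$, put
$$M=\rad(P_1,\dots,P_k)+h(b),\qquad \cH=\sum_i h(P_i),\qquad
\cH(u)=\sum_i h(u(P_i)).$$
Let $F_0$ be the set of those $u\in F$ for which there is a constant
$C_u$ with
$$\cH(u)\le C_uM+\eps\,\cH$$
for all $k$, all generic $k$-tuples and all constants $\eps>0$. As
$\cH$ is infinite, the usual inequalities for the height of a sum, a
product and an inverse show that $F_0$ is a subfield of $F$ containing
$K$. We have to prove that it contains the $y_{\alpha\beta}$.

We may number the coordinates so that $x_1,\dots,x_d$ is a
transcendence basis of $F$ over $E$. Let $\partial_1,\dots,\partial_d$
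be the commuting $E$-derivations of $F$ which extend the operators
$x_j\,\partial/\partial x_j$ of $E(x_1,\dots,x_d)$. We claim that
\begin{equation}\label{claim}
\partial_ju/u\in F_0\qquad\mbox{whenever}\qquad
u\in F_0^*\cup\{x_1,\dots,x_n\}.
\end{equation}
Given such a $u$ and a generic tuple, consider the point
$$Q=\big(b;\ P_1,u(P_1);\ \dots;\ P_k,u(P_k)\big)$$
of a larger torus, and let $V$ be its Zariski closure over $K$. By
(\ref{radh}), $\rad Q$ is at most a constant multiple of $M$ plus
$2\cH(u)$, and the last term can be omitted if $u$ is a coordinate.
Hence $\rad Q\le C'M+\eps\cH$ for every constant $\eps>0$, with $C'$
independent of $k$ and of the tuple. Since $u$ is a rational function
of $b$ and $x$ with coefficients in $K$, we also have
$h(Q)\le C_k(M+\cH)$ for some constant $C_k$. Applying (\ref{utangent})
with its $\eps$ small in terms of $C_k$, we obtain
$$h(T_QV)\le(C'+1)M+\eps\,\cH\qquad\mbox{for every constant }\eps>0.$$

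The function field of $V$ is $K(Q)\cong E(X^k)$. The space $T_QV$
consists of the tuples $(\partial q/q)$, where $q$ runs through the
entries of $Q$ and $\partial:K(Q)\to\cK$ is a $K$-derivation. The
components belonging to $b$ vanish exactly when $\partial$ is
$E$-linear. So the subspace of $T_QV$ on which they vanish is
$U_1\oplus\dots\oplus U_k$, where $U_i\subset\cK^{n+1}$ is spanned by
the $d$ vectors
$$\Big(\frac{\partial_jx_1}{x_1},\dots,\frac{\partial_jx_n}{x_n},
\frac{\partial_ju}{u}\Big)(P_i),\qquad j=1,\dots,d.$$
The first $d$ columns of this matrix form the identity. Therefore
$(\partial_ju/u)(P_i)$ is, up to sign, a ratio of two Pl\"ucker
coordinates of $U_i$. By Lemma~\ref{sub},
$$\cH(\partial_ju/u)\le\sum_ih(U_i)\le h(T_QV),$$
which proves (\ref{claim}).

It follows that $F_0$ is stable under the $\partial_j$ and, by
induction on the multi-index $\gamma$, that it contains all
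$\partial^\gamma x_s/x_s$. Hence the power series
$$\xi_s=\sum_{\gamma}\frac{\partial^\gamma x_s}{x_s}\,
\frac{t^\gamma}{\gamma!},\qquad s=1,\dots,n,$$
lie in $F_0[[t_1,\dots,t_d]]$. The Taylor map
$u\mapsto\sum_\gamma\partial^\gamma u\;t^\gamma/\gamma!$ is a
homomorphism of $E$-algebras, so $(x_1\xi_1,\dots,x_n\xi_n)$ is an
$F[[t]]$-point of $X$. It is centered at the tautological point
$x\in X(F)$, and its first $d$ coordinates are $x_je^{t_j}$. The
projection to these coordinates is \'etale at $x$, so we have
parametrized the whole formal neighborhood of $x$ in $X_F$. As $X_F$ is
integral, a polynomial $g$ over $F$ vanishes on $x^{-1}X_F$ if and only
if $g(\xi_1,\dots,\xi_n)=0$. For $\deg g\le\delta$ this is a system of
linear equations over $F_0$ in the coefficients of $g$. The reduced
echelon basis of its space of solutions therefore has coefficients in
$F_0$, and these coefficients are the $y_{\alpha\beta}$. \BOX

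\section{Irreducible families of relations}

Let $l\ge3$ and $n=l-1$. For $z\in G^l$ we write
$$[z]=(z_1/z_l,\dots,z_{l-1}/z_l)\in\Gm^n.$$
Thus $\supp[z]$ is the set of primes at which the $v_\pp(z_i)$ are not
all equal.

\begin{defn}
A {\bf family} is a nonempty hyperfinite set $\Sigma\subset\cN_l$. Its
{\bf closure} is the Zariski closure over $\cK$ of
$\{[z]:z\in\Sigma\}$. A subfamily is {\bf dense} if it has the same
closure.
\end{defn}

The next proposition contains all the arithmetic that we need. Its
first part says that the members of one relation share their primes.
Its second part says that different relations cannot share too many.

\begin{prop}\label{key}
Let $\Sigma$ be a family whose closure is irreducible and of positive
dimension. Then there exist $z^0\in\Sigma$, a hyperfinite set $S$ of
primes and a constant $\alpha>0$ with the following properties. For
$z\in\Sigma$, write
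$$x_i=z_i/z_i^0\in G,\qquad \lambda(z)=h([x])+w(S).$$
\begin{itemize}
\item[\rm (I)] For $z\in\Sigma$ and $\pp\notin S$, the maximum and the
minimum of $v_\pp(x_1),\dots,v_\pp(x_l)$ are each attained at least
twice.
\item[\rm (II)] There is no dense subfamily $\Sigma'$ for which one can
find a hyperfinite set $T$ of primes and a constant $L$ such that, for
all $z\in\Sigma'$,
$$w(T)\le L\,\lambda(z)\qquad\mbox{and}\qquad
w(\supp[x]\smallsetminus T)\le\alpha\,\lambda(z).$$
\end{itemize}
\end{prop}

\pf The closure $X$ has a dense set of rational points and so is
geometrically integral. It lies in a hyperplane, and we may form the
functions $y$ of Section~3.

We first note that the exponent vectors of these monomial functions
generate a subgroup of finite index in $\ZZ^n$. Otherwise some nonzero
$e\in\ZZ^n$ is orthogonal to all of them, and $X$ is stable under the
group $(t^{e_1},\dots,t^{e_n})$. For $z\in\Sigma$ we then have
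$z_l+\sum_{i<l}z_it^{e_i}=0$ identically in $t$. This gives a vanishing
proper subsum, contrary to the definition of a relation.

Choose $z^0\in\Sigma$ for which $h(y([z^0]))$ is least, and replace $X$
by $[z^0]^{-1}X$. The new tuple $b$ is the old $y([z^0])$, and the new
$y([x])$ is the old $y([z])$. So for every point $P=[x]$ coming from
$\Sigma$ we have $h(b)\le h(y(P))$. By the previous paragraph, a fixed
positive power of each coordinate of $P$ is a Laurent monomial in the
ratios of the entries of $y(P)$ to those of $b$. Hence
\begin{equation}\label{lower}
h(P)+h(b)\le C_1\,h(y(P))
\end{equation}
for all these points, with a constant $C_1$.

The new $X$ lies in the hyperplane with coefficients
$z_1^0,\dots,z_l^0$, none of which is zero. Consequently every monomial
of degree at most one occurs in one of the basis elements
(\ref{echelon}) of degree at most one. A suitable combination of these
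elements with ordinary integer coefficients gives an equation
$$c_1x_1+\dots+c_lx_l=0\qquad\mbox{for all }z\in\Sigma,$$
where $c_i\in\cK^*$ and $h(c_i)\le h(b)+O(1)$. Let $S$ consist of the
primes in $\supp(c_1,\dots,c_l)$ and their complex conjugates. Then
$w(S)\le C_2(h(b)+1)$ by (\ref{radh}). For $\pp\notin S$ the equation
shows that the least of the $v_\pp(x_i)$ is attained twice. As
$x_i\bar x_i=1$, we have $v_{\bar\pp}(x_i)=-v_\pp(x_i)$, so the same
statement for $\bar\pp$ gives the assertion on the maximum. This
proves (I).

Now let $z^{(1)},\dots,z^{(k)}\in\Sigma$ give a generic tuple
$(P_1,\dots,P_k)$ on $X$. Proposition~\ref{generic}, with
$\eps=1/(2C_1)$, and (\ref{lower}) yield
$$\sum_i\big(h(P_i)+h(b)\big)\le
C_3\big(\rad(P_1,\dots,P_k)+h(b)\big)$$
with $C_3$ independent of $k$. For $k\ge2C_3$ the last term is absorbed
by the left side. Since the $h(P_i)$ are infinite, we get for all such
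$k$
\begin{equation}\label{linear}
\sum_i\lambda(z^{(i)})\le C_4\,\rad(P_1,\dots,P_k),
\end{equation}
again with $C_4$ independent of $k$. Put $\alpha=1/(2C_4)$. If
$\Sigma'$, $T$ and $L$ were as in (II), we could take the generic tuple
from $\Sigma'$, and then
$$\rad(P_1,\dots,P_k)\le w(T)+\alpha\sum_i\lambda(z^{(i)})
\le\Big(\frac Lk+\alpha\Big)\sum_i\lambda(z^{(i)}).$$
The sum is positive, so this contradicts (\ref{linear}) for large $k$.
\BOX\\

We will obtain irreducible families in the following way. Suppose that
some families have been declared {\em large}, that at least one is
large, and that whenever a large family is the union of two
subfamilies, one of them is large. The Zariski topology being
noetherian, there is a large family whose closure is minimal among the
closures of large families. We call it a {\bf minimal} large family.
Its closure is irreducible, and all its large subfamilies are dense.

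\section{Exponents greater than one half}

\begin{prop}\label{above}
For $l\ge2$ and $\theta>1/2$ there is a constant $C$ such that, for all
finite subsets $A_1,\dots,A_l$ of $G$,
$$|\cN_l\cap(A_1\times\dots\times A_l)|\le
C\,\big(|A_1|\cdots|A_l|\big)^\theta.$$
\end{prop}

\pf The case $l=2$ is clear, so let $l\ge3$. For a finite set
$\Sigma\subset\cN_l$, define
$$Z(\Sigma)=\max\ \sum_{z\in\Sigma}\ \prod_{i=1}^l\mu_i(z_i)^\theta,$$
the maximum being over all probability measures $\mu_1,\dots,\mu_l$ on
$G$. Taking $\mu_i$ uniform on $A_i$, we see that it is enough to bound
$Z$. Suppose that it is unbounded, and call a family large if its $Z$
is infinite. Since $Z$ is subadditive, there is a minimal large family
$\Sigma$. If its closure were a point, each coordinate of $z\in\Sigma$
would determine $z$, and the inequality
$\prod_i\mu_i(z_i)^\theta\le\frac1l\sum_i\mu_i(z_i)^{l\theta}$ would
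give $Z(\Sigma)\le1$. So Proposition~\ref{key} applies to $\Sigma$, and
we use its notation.

Choose $\mu_1,\dots,\mu_l$ attaining the maximum, and define a
probability measure on $\Sigma$ by
$\mu(z)=Z(\Sigma)^{-1}\prod_i\mu_i(z_i)^\theta$. It has three
properties.
\begin{itemize}
\item[(a)] The $i$-th marginal of $\mu$ is $\mu_i$. Indeed, multiply
$\mu_i$ by $1+s$ on a set $B$ and normalize it again. The logarithmic
derivative at $s=0$ of the maximized sum is
$\theta\,(\mu(z_i\in B)-\mu_i(B))$, and it must vanish.
\item[(b)] For all sets $B_i\subset G$ we have
$\mu(z_i\in B_i\mbox{ for all }i)\le\prod_i\mu_i(B_i)^\theta$. This
follows from maximality, on comparing with the normalized restrictions
of the $\mu_i$ to the $B_i$.
\item[(c)] A subfamily $\Sigma'$ whose measure exceeds a positive
constant is dense, because $Z(\Sigma')\ge\mu(\Sigma')Z(\Sigma)$ is
infinite.
\end{itemize}

For $\pp\notin S$ let $q_\pp=\mu(\pp\in\supp[x])$. We claim that there
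is a constant $c>0$ such that $q_\pp=0$ or $q_\pp\ge c$. If $q_\pp>0$,
there are a relation of positive measure and a threshold $t$ with
$\min_iv_\pp(x_i)<t\le\max_iv_\pp(x_i)$. Put
$$m_i=\mu\big(v_\pp(x_i)\ge t\big),\qquad m=\max_i m_i>0,\qquad
m'=\max_i(1-m_i)>0.$$
By Proposition~\ref{key}(I), if $v_\pp(x_i)\ge t$, then
$v_\pp(x_j)\ge t$ for some $j\ne i$. So (a) and (b) give
$m\le l\,m^{2\theta}$, that is,
$$m\ge c_1:=l^{-1/(2\theta-1)}.$$
In the same way $m'\ge c_1$. The probability that some $v_\pp(x_i)$ is
at least $t$ is at least $m$. The probability that all of them are at
least $t$ is at most
$$\prod_im_i^\theta\le m^{(l-1)\theta}(1-m')^\theta\le
m\,(1-c_1)^\theta,$$
since $(l-1)\theta\ge1$. Subtracting, we get
$q_\pp\ge c:=c_1\big(1-(1-c_1)^\theta\big)$, as claimed.

Let $T_0$ be the hyperfinite set of primes $\pp\notin S$ with
$q_\pp>0$. The function $w(\supp[x]\cap T_0)$ is at most $w(T_0)$, and
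its mean is at least $c\,w(T_0)$. Hence the relations of positive
measure on which it is at least $c\,w(T_0)/2$ form a subfamily
$\Sigma'$ of measure at least $c/2$. It is dense by (c). For
$z\in\Sigma'$ we have $\supp[x]\subset S\cup T_0$ and, by (\ref{radh}),
$$w(S\cup T_0)\le w(S)+\frac2c\,\rad[x]\le\frac{4l}c\,\lambda(z).$$
This contradicts Proposition~\ref{key}(II). \BOX\\

We write $\pi_{ij}(z)=(z_i,z_j)$. The following consequence shows that
a set of relations which nearly attains the exponent $1/2$ must have
very large projections to all pairs of coordinates.

\begin{cor}\label{pairs}
Let $l\ge3$ and $\eps>0$. There is a constant $C$ with the following
property. If $A_1,\dots,A_l\subset G$ are finite and nonempty,
$N=|A_1|\cdots|A_l|$ and
$\Sigma\subset\cN_l\cap(A_1\times\dots\times A_l)$, then for $i\ne j$,
$$|\Sigma|\le C\,N^{\frac12+\eps}
\left(\frac{|\pi_{ij}\Sigma|}{|A_i|\,|A_j|}\right)^{1/2}.$$
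\end{cor}

\pf Let $(i,j)=(1,2)$ and $m=l-2$. Every vanishing sum of elements of
$G$ splits into relations, and $-1\in G$. So Proposition~\ref{above}
shows that a finite set $A\subset G$ contains
$O(|A|^{2m(1/2+\eps)})$ solutions of
$a_1+\dots+a_m=a'_1+\dots+a'_m$. Equivalently, the Fourier transform of
$1_A$, on the compact dual of the discrete additive group $K$, has
$L^{2m}$ norm $O(|A|^{1/2+\eps})$. By Plancherel's theorem and
H\"older's inequality, $r=1_{A_3}*\dots*1_{A_l}$ satisfies
$$\|r\|_{\ell^2}\le C\,\big(|A_3|\cdots|A_l|\big)^{\frac12+\eps}.$$
For $(a,a')\in\pi_{12}\Sigma$ the sum $a+a'$ is nonzero, and so it
determines $(a,a')$ up to order. Hence
$$|\Sigma|\le\sum_{(a,a')\in\pi_{12}\Sigma}r(-a-a')\le
\big(2\,|\pi_{12}\Sigma|\big)^{1/2}\,\|r\|_{\ell^2}.\qquad\BOX$$

\section{The critical exponent}

We prove Theorem~\ref{count} in this section. Suppose that it fails for
some $l\ge3$. Then for each $\nu\ge2$ there are finite sets for which
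the number of relations exceeds $\nu\,(\prod|A_i|)^{1/2-1/\nu}$.
Passing to the ultraproduct, we obtain hyperfinite sets
$A_1,\dots,A_l$, which we now fix, with $N=\prod|A_i|$ infinite.

\begin{defn}
A family $\Sigma\subset A_1\times\dots\times A_l$ is {\bf critical} if
$|\Sigma|\ge N^{1/2-\eps}$ for every constant $\eps>0$.
\end{defn}

Critical families exist by our assumption. If a critical family is
divided into finitely many parts, one of the parts is critical. The
next lemma allows us to replace one coordinate by a fixed element in
any condition that involves only two coordinates.

\begin{lemma}\label{freeze}
Let $\Sigma$ be critical and $i\ne j$. Then there is $g\in A_j$ such
that
$$\Sigma(g)=\{\ z\in\Sigma\ :\ (z_i,g)\in\pi_{ij}\Sigma\ \}$$
is critical.
\end{lemma}

\pf Choose $g$ for which $|\Sigma(g)|$ is largest. Let $\eps>0$ be a
constant, and regard $\pi_{ij}\Sigma$ as a bipartite graph. By
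Corollary~\ref{pairs}, the number of $z\in\Sigma$ for which $z_i$ has
fewer than $N^{-\eps}|A_j|$ neighbors is $O(N^{1/2-\eps/4})$, which is
less than $|\Sigma|/2$. Averaging over $A_j$, we find
$|\Sigma(g)|\ge N^{-\eps}|\Sigma|/2$. As $\eps$ is arbitrary,
$\Sigma(g)$ is critical. \BOX\\

\noindent{\bf Proof of Theorem~\ref{count}:} Let $\Sigma$ be a minimal
critical family. Its closure is not a point, since otherwise
$|\Sigma|\le\min|A_i|\le N^{1/3}$. Let $z^0$, $S$, $\alpha$, $x$ and
$\lambda$ be as in Proposition~\ref{key}. All critical subfamilies of
$\Sigma$ are dense, and we will construct one which violates part (II)
of that proposition. For $u\in G$ put
$$\|u\|=\sum_{\pp\notin S}|v_\pp(u)|\,w(\pp).$$
Then $\|uu'\|\le\|u\|+\|u'\|$, and (\ref{radh}) shows that
$$\Delta(z):=\max_{i,j}\|x_i/x_j\|\le2\lambda(z).$$

\noindent{\em Step 1: a common center.} For $a\in A_1$ occurring as a
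first coordinate in $\Sigma$, let $\rho(a)$ be a median of $\Delta$ on
the fiber $\{z\in\Sigma:z_1=a\}$. The subfamilies
$$\Sigma^-=\{\Delta(z)\le\rho(z_1)\}\qquad\mbox{and}\qquad
\Sigma^+=\{\Delta(z)\ge\rho(z_1)\}$$
each contain at least half of every fiber. Apply Lemma~\ref{freeze} to
$\Sigma^-$ with $(i,j)=(1,2)$ to obtain $g$, and put $o=g/z^0_2$. Let
$\Sigma_1$ be the set of $z\in\Sigma^+$ with
$(z_1,g)\in\pi_{12}\Sigma^-$. It has at least half as many elements as
$\Sigma^-(g)$ and so is critical. For $z\in\Sigma_1$ we have
$\|x_1/o\|\le\rho(z_1)\le\Delta(z)$. Setting
$$u_i=x_i/o,\qquad R(z)=\max_i\|u_i\|,$$
we conclude that $R(z)\le2\Delta(z)\le4\lambda(z)$ on $\Sigma_1$. Note
that $u_i$ depends only on $z_i$. Division by $o$ shifts all $l$
valuations equally, so Proposition~\ref{key}(I) gives
\begin{equation}\label{share}
|v_\pp(u_i)|\le\max_{j\ne i}|v_\pp(u_j)|\qquad
\mbox{for all $i$ and all $\pp\notin S$.}
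\end{equation}

\noindent{\em Step 2: a common scale.} By (\ref{share}),
$\|u_i\|\le\sum_{j\ne i}\|u_j\|$. So there are indices $i\ne j$ and a
critical subfamily of $\Sigma_1$ on which
$$R(z)=\|u_i\|\qquad\mbox{and}\qquad
\|u_j\|\le\|u_i\|\le l\,\|u_j\|.$$
The second condition involves only $(z_i,z_j)$. By Lemma~\ref{freeze},
it holds on a smaller critical subfamily $\Sigma_2$ with $u_j$ replaced
by a fixed element $u^*$. With $H=l\,\|u^*\|$ we have
$H/l\le R(z)\le H$ there. Hence
\begin{equation}\label{scale}
\max_i\|u_i\|\le H\le4l\,\lambda(z)\qquad\mbox{for all }z\in\Sigma_2.
\end{equation}

\noindent{\em Step 3: a common set of primes.} Let
$\beta=\alpha/(4l)$. For a hyperfinite set $T\supset S$ of primes,
define
$$r_T(z)=\sum_{i=1}^l\ \sum_{\pp\notin T}|v_\pp(u_i)|\,w(\pp).$$
We start with the family $\Sigma'=\Sigma_2$ and with $T=S$, so that
$r_T\le lH$. If the part of $\Sigma'$ where $r_T\le\beta H$ is
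critical, we replace $\Sigma'$ by this part and stop. This happens at
once if $H=0$.

Otherwise the part where $r_T>\beta H$ is critical. By (\ref{share}), a
prime outside $T$ that lies in $\supp u_i$ also lies in $\supp u_j$ for
some $j\ne i$. So there are indices $i\ne j$ and a critical subfamily
on which
$$\sum_{\pp\in\supp u_j\smallsetminus T}|v_\pp(u_i)|\,w(\pp)\ \ge\
\frac{\beta H}{l^2}.$$
This condition again involves only $(z_i,z_j)$. By Lemma~\ref{freeze},
it holds on a smaller critical subfamily with $u_j$ replaced by one of
its values $u'$. We take this subfamily as the new $\Sigma'$, and
$T\cup\supp u'$ as the new $T$. The weight of $T$ has grown by at most
$\|u'\|\le H$, while $r_T$ has dropped by at least $\beta H/l^2$ at
every point of the new $\Sigma'$.

The procedure therefore stops after at most $l^3/\beta$ enlargements.
We are left with a critical, hence dense, subfamily $\Sigma'$. For
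$z\in\Sigma'$, the inequalities (\ref{scale}) give
$$w(T)\le w(S)+\frac{l^3}\beta H\le
\Big(1+\frac{4l^4}\beta\Big)\lambda(z),$$
and, since $[x]=[u]$,
$$w(\supp[x]\smallsetminus T)\le r_T(z)\le\beta H\le
\alpha\,\lambda(z).$$
This contradicts Proposition~\ref{key}(II) and proves the theorem.
\BOX

\section{Eigenfunctions and their moments}

We return to ordinary finite sets. The gain in Theorem~\ref{count} lets
us pass from sets to arbitrary coefficients.

\begin{lemma}\label{weights}
Let $l\ge3$, and let $\eta\in(0,1/2)$ be admissible in
Theorem~\ref{count}. There is a constant $C$ such that for all finitely
supported $a_1,\dots,a_l:G\to\CC$ with $\|a_i\|_{\ell^2}=1$,
$$\sum_{z\in\cN_l}\ \prod_{i=1}^l|a_i(z_i)|\le
C\,\prod_{i=1}^l\|a_i\|_{\ell^\infty}^{2\eta}\le C.$$
\end{lemma}

\pf For $s\ge0$, the set on which $2^{-s-1}<|a_i|\le2^{-s}$ has at most
$4^{s+1}$ elements, and it is empty unless
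$2^{-s}<2\|a_i\|_{\ell^\infty}$. Apply Theorem~\ref{count} to each
product of such sets. The sum is then at most a constant times
$$\prod_{i=1}^l\ \sum_{2^{-s}<2\|a_i\|_{\ell^\infty}}
2^{-s}\,4^{(s+1)(\frac12-\eta)},$$
and each factor is a geometric series with ratio $2^{-2\eta}$.
\BOX\\

\noindent{\bf Proof of Theorem~\ref{main}:} We may assume that
$\|f\|_{L^2}=1$, that $f$ is not constant and that $p=2m$ is an even
integer. The frequencies $\xi$ of $f$ lie in the dual lattice
$\Lambda\subset\CC$ of $\TT$ and on a circle centered at the origin.
Let $a_\xi$ be the Fourier coefficients, and let $Q$ be the quadratic
form $|\xi|^2$ in a basis of $\Lambda$.

Suppose first that $Q$ is not proportional to a rational form. Write
$Q=\sum t_jQ_j$, where the $Q_j$ are nonzero rational forms and the
real numbers $t_j$ are linearly independent over $\QQ$. Then $Q_1$ is
constant on the lattice points of the circle, and it is not
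proportional to $Q$. By B\'ezout's theorem there are at most four such
points, so $\|f\|_{L^\infty}\le2$.

Otherwise the ratio of the two basis vectors generates an imaginary
quadratic field $K$, which depends only on $\TT$. Dividing all
frequencies by one of them, we identify them with elements of $G$
without changing their additive relations. Now
$$\|f\|_{L^{2m}}^{2m}\le
\sum_{\xi_1+\dots+\xi_m-\xi_{m+1}-\dots-\xi_{2m}=0}\
\prod_{i=1}^{2m}|a_{\xi_i}|.$$
Each vanishing sum on the right splits into relations. So the right
side is bounded by a sum, over the partitions of $\{1,\dots,2m\}$ into
blocks of size at least two, of products of sums over relations. A
block of size two contributes a factor at most $1$, by the
Cauchy-Schwarz inequality. A larger block contributes a bounded factor,
by Lemma~\ref{weights}. \BOX\\

\noindent{\bf Proof of Corollary~\ref{gauss}:} The number of
frequencies of $f_j$ tends to infinity, so we are in the second case of
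the proof above. Let $f=f_j$ with $j$ large and put
$\sigma=\max|a_\xi|$. We have $a_{-\xi}=\overline{a_\xi}$ and, for each
fixed $m\ge1$,
$$\int_\TT f^m=\sum_{\xi_1+\dots+\xi_m=0}a_{\xi_1}\cdots a_{\xi_m}.$$
A solution which cannot be split into pairs $(\xi,-\xi)$ splits into
relations one of which has length at least three. By
Lemma~\ref{weights}, these solutions contribute $O(\sigma^c)$ for some
$c>0$. The solutions that split into pairs according to a given
matching of the indices contribute $(\sum|a_\xi|^2)^{m/2}=1$. If a
solution is compatible with two different matchings, their union
contains a cycle of length at least four, along which the frequencies
agree up to sign. Such solutions contribute, in absolute value,
$O(\sum|a_\xi|^4)=O(\sigma^2)$. Hence the $m$-th moment tends to the
number of perfect matchings of $m$ points. This is the $m$-th moment of
the standard Gaussian law, which is determined by its moments. \BOX

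\begin{rem}
The argument is by contradiction in an ultrapower, and it gives no
value for $\eta$ or for $C(\TT,p)$. In particular it does not decide
whether $C(\TT,p)$ can be taken to be $O(\sqrt p)$.
\end{rem}

\end{document}
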